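\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\FC}{\mathcal{FC}}
\newcommand{\D}{\mathbb D}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}
\title{\bf Stochastic heat equation with distributional drift below the exponent $-3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract.} We prove weak well-posedness of the stochastic heat equation on an interval, driven by space-time white noise, for every drift in the Besov space $\cC^\alpha$ with $\alpha>-2$. The previously known range was $\alpha>-3/2$. The solutions with smoothed drifts converge in law to a strong Feller process, which is the unique energy solution of the equation. A counterexample shows that the convergence fails at $\alpha=-2$. Two concrete drifts are treated in the last section.

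\medskip
\noindent\textbf{Key words and phrases.} Stochastic heat equation, distributional drift, Dirichlet forms, Fukushima's decomposition, local control, energy solutions.

\medskip
\noindent\textbf{2020 Mathematics Subject Classification.} Primary 60H15; Secondary 31C25, 60H50.

\section{Introduction}

A classical theorem of Gy\"ongy and Pardoux \cite{GyP} says that space-time white noise $\dot W$ makes the equation
\begin{equation}\label{SHE}
\partial_tu=\tfrac12\partial_x^2u+b(u)+\dot W,\qquad u(0,\cdot)=w,
\end{equation}
well posed for every bounded measurable $b:\mathbb R\to\mathbb R$. The equation describes a random string in a force field $b$. In many models the force is only a distribution, and one would like to know how irregular it may be. We measure regularity in the scale $\cC^\alpha=B^\alpha_{\infty,\infty}(\mathbb R)$. For instance, can a string move in a potential which is a frozen white noise in the height variable? The force then lies in $\cC^\alpha$, locally, only for $\alpha<-3/2$.

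Bounebache and Zambotti \cite{BZ} used Dirichlet forms to construct weak solutions when $b$ is a measure. The case of a Dirac mass is called the skew stochastic heat equation (see also \cite{LLZ}). Athreya, Butkovsky, L\^e and Mytnik \cite{ABLM} then proved, by stochastic sewing, strong well-posedness for a class containing finite measures and all $\cC^\alpha$ with $\alpha>-1$, and weak existence for $\alpha>-3/2$. Later Butkovsky and Mytnik \cite{BM} obtained weak uniqueness for $\alpha>-3/2$. Some special, more singular drifts, related to Bessel bridges, were studied in equilibrium in \cite{EZ,EA}. For general drifts with $\alpha\le-3/2$ we know of no existence or uniqueness result. Since the exponent given by scaling is $-3$, this leaves open where well-posedness really ends.

In this paper we show, for the unit interval with Dirichlet boundary conditions, that it ends at $\alpha=-2$. If $\alpha>-2$ and smooth drifts $b_n$ approximate $b\in\cC^\alpha$, then the corresponding solutions converge in law, and the limit depends only on $b$ (Theorem \ref{main}). The initial value is any deterministic function with slightly less than half a derivative in $L^2$. The limit solves (\ref{SHE}), and it is the only energy solution (Theorem \ref{energy}). For $\alpha\le-2$ the law of the solution is not a continuous function of the drift (Proposition \ref{sharp}).

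One step of our proof is in the spirit of the localization and pasting method of \cite{MMS} and Ma, Sun and Wang \cite{MSW}. They treat a form which cannot be handled globally by controlling it on each member of an increasing sequence of sets and pasting the local results. Our forms are symmetric. The reversible measure of (\ref{SHE}) has a density proportional to $e^U$ with respect to the Brownian bridge. Up to a harmless term, $U$ is the zero energy part of a Fukushima decomposition in the \emph{space} variable. It is unbounded and is defined only almost everywhere. We find sets on which the associated form is controlled by the Gaussian one, and paste. This identifies the domain of the form and makes the limit unique. An entropy estimate then allows deterministic initial values. Finally, Fukushima's decomposition in the \emph{time} variable produces the noise and the drift.

Two kinds of approximation should be distinguished. When the equation is solved anew for each $b_n$, any approximating sequence is allowed. When $b(u)$ is evaluated along the fixed limit process, we use even mollifiers. The reason is a product of distributions which is classically defined only for $\alpha>-3/2$, and which we control by a cancellation.

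Section \ref{s2} contains the convergence theorem: it is stated and discussed in Subsection \ref{s21} and proved in Subsection \ref{s22}. Section \ref{s3} gives the counterexample at $\alpha=-2$. In Section \ref{s4} we identify the drift and prove uniqueness. Section \ref{s5} contains examples.

\section{Convergence of the smoothed equations}\label{s2}
\subsection{Statement of the theorem and discussions}\label{s21}

We consider (\ref{SHE}) for $x\in[0,1]$ with $u(t,0)=u(t,1)=0$. Let $H=L^2(0,1)$, with norm $\|\cdot\|$ and basis $e_k=\sqrt2\sin(k\pi\,\cdot)$. Let $H^s$ be the space with norm $\|w\|_s^2=\sum_kk^{2s}\la w,e_k\ra^2$. For $0<s<1/2$ this is the usual Sobolev space, without boundary condition, and its closed balls are compact in $H$. Denote by $S_t$ the Dirichlet heat semigroup generated by $\frac12\partial_x^2$, by $\gamma$ the law of the Brownian bridge on $[0,1]$, and by $X=(X_x)$ the canonical path. Let $\gamma_t^w$ be the law at time $t$ of the solution of (\ref{SHE}) with $b=0$. We write $\Ent(\cdot|\cdot)$ for relative entropy.

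We call $b$ \emph{smooth} if $b\in C_b^\infty(\mathbb R)$. Then (\ref{SHE}) has a unique solution, whose law on $C([0,\infty);H)$ is denoted by $P_w^b$. As in \cite{ABLM}, $b_n\to b$ in $\cC^{\alpha-}$ means that $(b_n)$ is bounded in $\cC^\alpha$ and converges to $b$ in $\cC^{\alpha'}$ for all $\alpha'<\alpha$. Fix an even probability density $\varphi\in C_c^\infty(-1,1)$ and put $\varphi_\eta=\eta^{-1}\varphi(\cdot/\eta)$. Then $b*\varphi_\eta\to b$ in $\cC^{\alpha-}$ for every $b\in\cC^\alpha$.

The spaces $\cC^\alpha$ increase as $\alpha$ decreases, so it suffices to consider
\begin{equation}\label{par}
-2<\alpha\le-\tfrac32,\qquad 2+\tfrac3\alpha<\theta<\tfrac12 .
\end{equation}
Such a $\theta$ exists and is positive. Put
\[
\sigma=\alpha+2,\qquad \delta=-\alpha/3\in[\tfrac12,\tfrac23),\qquad \ep=1-\delta(2-\theta)\in(0,\tfrac14).
\]
Every $b\in\cC^\alpha$ is uniquely of the form
\[
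b=g''-g,
\]
with $g$ bounded and $\sigma$-H\"older continuous. If $b_n\to b$ in $\cC^{\alpha-}$, then $g_n\to g$ uniformly, with bounded H\"older norms. Let $G(a)=\int_0^ag$. For smooth $b$ and an interval $I\subset[0,1]$ define
\[
U_I=2\int_I(g'-G)(X_x)\,dx,\qquad U=U_{[0,1]},\qquad
\rho=\frac{e^U}{\int e^Ud\gamma},\qquad \mu=\rho\gamma .
\]
By Lemma \ref{mom} below, $U$, $\rho$ and $\mu$ extend by continuity to all $b\in\cC^\alpha$.

Let $\FC$ be the set of functions $f(\la\cdot,e_1\ra,\dots,\la\cdot,e_n\ra)$ with $n\ge1$ and $f\in C_b^\infty(\mathbb R^n)$, and let $\nabla$ be the gradient in $H$. The form
\[
\cE(F,\Psi)=\frac12\int\la\nabla F,\nabla\Psi\ra\,d\mu,\qquad F,\Psi\in\FC,
\]
is closable on $L^2(\mu)$, see (\ref{incl}). We denote its closure by $(\cE,D(\cE))$ and refer to \cite{MR} for the terminology of Dirichlet forms. For smooth $b$, the associated diffusion solves (\ref{SHE}) by \cite{AR}, so $\cE$ is the Dirichlet form of $(P^b_w)$.

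\begin{thm}\label{main}
Assume (\ref{par}) and let $b\in\cC^\alpha$. There are probability measures $P_w$, $w\in H^\theta$, on $C([0,\infty);H)$ with the following properties.

(i) If $b_n$ are smooth and $b_n\to b$ in $\cC^{\alpha-}$, then $P_w^{b_n}\to P_w$ weakly for every $w\in H^\theta$.

(ii) $(P_w)$ is a Markov family on $H^\theta$. Its transition function $(p_t)$ is $\mu$-symmetric, with Dirichlet form $(\cE,D(\cE))$, and has a spectral gap.

(iii) Given $R,T>0$, there is a constant $C$ such that, for $\|w\|_\theta,\|w'\|_\theta\le R$ and $0<t\le T$,
\begin{align}
\Ent(p_t(w,\cdot)\,|\,\gamma_t^w)&\le Ct^\ep,\label{ent}\\
\|p_t(w,\cdot)-p_t(w',\cdot)\|_{TV}&\le C\|w-w'\|^{\ep/2}\quad\text{if }\|w-w'\|\le t.\label{tv}
\end{align}
In particular, $(p_t)$ is strong Feller on $H^\theta$.
\end{thm}

\begin{rem}
Theorems \ref{main} and \ref{energy} lower the exponent $-3/2$ of \cite{ABLM,BM} to $-2$.
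\end{rem}
The settings are not identical. Those papers work on the line or with periodic or Neumann conditions, and they allow all bounded measurable initial values. Their uniqueness class is defined by time regularity of the drift term, and ours by an energy condition. Our proof uses that a scalar drift is always a gradient. It says nothing about pathwise uniqueness.

\begin{rem}
For every $\alpha>-2$, the admissible initial values include all $\frac12$-H\"older functions, all functions of bounded variation, and $\gamma$-almost every path.
\end{rem}

\subsection{Proof of the theorem}\label{s22}

Let $M$ bound both $\|g\|_\infty$ and the $\sigma$-H\"older seminorm of $g$. Constants $C$ may depend on $\alpha,\theta,\varphi,M$ and on indicated parameters, but never on derivatives of $g$. We write $\|\cdot\|_{p,\nu}$ for the $L^p(\nu)$ norm of real or $H$-valued functions, and $\|\cdot\|_\mu=\|\cdot\|_{2,\mu}$.

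Fix an interval $I$ and a continuous path outside its interior. Let $\gamma_I$ be the law obtained by filling in $X=m+\beta$ on $I$, where $m$ is the affine interpolation of the boundary values and $\beta$ is a Brownian bridge from $0$ to $0$. For smooth $b$ put $\rho_I=e^{U_I}/\int e^{U_I}d\gamma_I$ and $\mu_I=\rho_I\gamma_I$. Write $E_I$ and $\Var_I$ for mean and variance under $\mu_I$. Since $U_I$ is additive in $I$, the $\mu_I$ are conditional laws of $\mu$, and $E_IE_J=E_I$ for $J\subset I$. All estimates for $\mu_I$ will be uniform in the outside path.

The first lemma uses the forward-backward description of the zero energy part in Fukushima's decomposition (cf. \cite{FPS}).

\begin{lem}\label{mom}
Let $b$ be smooth, $\ell=|I|$ and $Z=U_I+2\int_IG(m_x)dx$. For $2\le p<\infty$,
\begin{equation}\label{Z}
\|Z\|_{p,\gamma_I}\le C\sqrt{p\ell}\,\|g\|_\infty,\qquad
\|\rho_I\|_{p,\gamma_I}+\|\rho_I^{-1}\|_{p,\gamma_I}\le C_p,
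\end{equation}
where $C$ is absolute and $C_p$ depends only on $p$ and a bound for $\|g\|_\infty$. Moreover,
\begin{equation}\label{near}
\|\rho_I-1\|_{2,\gamma_I}\le C\ell^{(1+\sigma)/2}.
\end{equation}
\end{lem}
\begin{proof}
Take $I=[0,\ell]$ and put $Y_x=g(m_x+\beta_x)-g(m_x)$. The covariation of $Y$ and $\beta$ is the difference of a backward and a forward integral. Hence, with hats denoting reversal of $I$,
\[
\int_Ig'(X_x)dx=[Y,\beta]_\ell=-\int_IY\,d\beta-\int_I\hat Y\,d\hat\beta .
\]
We have $d\beta=dB-\beta\,dx/(\ell-x)$ with a Brownian motion $B$. By the Burkholder--Davis--Gundy inequality, with norms taken under $\gamma_I$,
\[
\Big\|\int_IY\,d\beta\Big\|_p\le C\sqrt p\Big(\int_I\|Y_x\|_p^2dx\Big)^{1/2}+\int_I\frac{\|Y_x\beta_x\|_p}{\ell-x}\,dx .
\]
The reversed integral is treated in the same way. Also $\|\beta_x\|_p\le C\sqrt{p(\ell-x)}$ and $|G(X)-G(m)|\le\|g\|_\infty|\beta|$. Using $|Y|\le2\|g\|_\infty$ we get the first bound in (\ref{Z}). It controls all exponential moments of $|Z|$ and so gives the second. Using $|Y|\le M|\beta|^\sigma$ instead, we get $\|Z\|_4\le C\ell^{(1+\sigma)/2}$. Now (\ref{near}) follows from $|e^Z-1|\le|Z|e^{|Z|}$.
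\end{proof}

For $I=[0,1]$ we have $m=0$, so $Z=U=:U^g$ is linear in $g$. Thus $U^g$ extends continuously to bounded uniformly continuous $g$, and uniform convergence $g_n\to g$ implies
\begin{equation}\label{rho}
\rho_n\to\rho\quad\text{and}\quad\rho_n^{-1}\to\rho^{-1}\quad\text{in }L^p(\gamma)\text{ for all }p<\infty .
\end{equation}
For $1<p<\infty$, let $\D^p$ be the domain of the closure of $\nabla:\FC\subset L^p(\gamma)\to L^p(\gamma;H)$. This closure exists by Gaussian integration by parts along the $e_k$, and $\D^p$ contains the Lipschitz functions on $H$. H\"older's inequality shows that $\cE$ is closable and that
\begin{equation}\label{incl}
\D^4\subset D(\cE)\subset\D^{3/2}\quad\text{continuously.}
\end{equation}
The next proposition is the localization and pasting step.

\begin{prop}\label{paste}
Let $b\in\cC^\alpha$. If $F\in\D^{3/2}$ is bounded and $\|\nabla F\|_\mu<\infty$, then $F\in D(\cE)$.
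\end{prop}
\begin{proof}
Put $g_j=g*\varphi_{2^{-j}}$ for $j\ge0$, $g_{-1}=0$, and $Y_j=U^{g_j-g_{j-1}}$. Then $U=\sum_jY_j$. Each $Y_j$ is Lipschitz on $H$ with constant $C4^j$, and $\|Y_j\|_{p,\gamma}\le C_p2^{-j\sigma}$ by (\ref{Z}). Define
\[
\Xi=\sum_{j\ge0}\big(2^{j\sigma/2}|Y_j|-1\big)^+ .
\]
The gradient of the $j$th term is bounded by $C8^j$. It vanishes outside a set of $\gamma$-measure at most $C_p2^{-jp\sigma/2}$, with $p$ arbitrary. Hence the series converges in $\D^4$. Clearly $|U|\le C(1+\Xi)$. So on $V_N=\{\Xi<2N\}$ we have the local control
\begin{equation}\label{control}
C_N^{-1}\le\rho\le C_N .
\end{equation}
The function $\chi_N=(2-\Xi/N)^+\wedge1$ vanishes outside $V_N$, and $\chi_N\to1$ in $\D^4$.

By (\ref{control}), $F\chi_N\in\D^{3/2}$ has its gradient in $L^2(\gamma;H)$. The coordinates $\la X,e_k\ra$ are independent under $\gamma$. By conditioning on finitely many of them and mollifying, we get uniformly bounded $F_k\in\FC$ with $F_k\to F\chi_N$ in $\D^2$. Now $F_k\chi_{2N}\in\D^4\subset D(\cE)$ and $\chi_N\chi_{2N}=\chi_N$. Furthermore,
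\[
\nabla(F_k\chi_{2N}-F\chi_N)=\chi_{2N}\nabla(F_k-F\chi_N)+(F_k-F\chi_N)\nabla\chi_{2N}.
\]
Both terms tend to $0$ in $L^2(\mu;H)$, by (\ref{control}) and dominated convergence. Thus $F\chi_N\in D(\cE)$. Finally $F\chi_N\to F$ and $\nabla(F\chi_N)\to\nabla F$ in $L^2(\mu)$, so $F\in D(\cE)$.
\end{proof}

We turn to estimates which are uniform in the smoothing. The first one adapts the recursion over scales used for spectral gaps of spin systems (cf. \cite{Mar}).

\begin{lem}\label{poin}
For smooth $b$, every interval $I$ and every $F\in\FC$,
\[
\Var_IF\le C|I|^2E_I\|1_I\nabla F\|^2,
\]
where $C$ depends only on a bound for $\|g\|_\infty$.
\end{lem}
\begin{proof}
Fix $F$ and $c>0$, and put $\Gamma_I=E_I\|1_I\nabla F\|^2+c|I|$. Let $\kappa$ be the supremum of $\Var_IF/(|I|^2\Gamma_I)$ over all intervals and outside paths. The function $\nabla F(X)(x)$ is bounded in $(X,x)$. Hence, by (\ref{Z}), $\Var_IF\le C_FE_I(\int_I|\beta|)^2\le C_F'|I|^3$. Therefore $\kappa<\infty$.

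Let $x_1,x_2$ divide $I$ in the ratios $2:3$ and $3:2$. Put $f=F-E_IF$ and $f_i=E_I[f|X_{x_i}]$. Expanding $E_I(f-f_1-f_2)^2\ge0$ gives
\begin{equation}\label{two}
\Var_IF\le E_I(f-f_1)^2+E_I(f-f_2)^2+2E_I(f_1f_2).
\end{equation}
Given $X_{x_i}$, the paths on the two subintervals $I',I''$ are independent. By tensorization of the variance,
\[
E_I(f-f_i)^2\le E_I\Var_{I'}F+E_I\Var_{I''}F\le\tfrac9{25}\kappa|I|^2\Gamma_I .
\]
Under $\gamma_I$, the pair $(X_{x_1},X_{x_2})$ is Gaussian with correlation $2/3$. Nelson's hypercontractivity therefore gives $\|f_1f_2\|_r\le\|f_1\|_{5r/3}\|f_2\|_{5r/3}$ under $\gamma_I$. We take $r=21/20$, and pass between $\mu_I$ and $\gamma_I$ by H\"older's inequality and (\ref{Z}):
\[
E_I(f_1f_2)\le C\prod_i\|f_i\|_{7/4,\gamma_I}\le C\prod_i\|f_i\|_{9/5,\mu_I}
\le C\|f\|_{9/5,\mu_I}^2\le C\|F-\gamma_I(F)\|_{19/10,\gamma_I}^2 .
\]
The covariance of $\gamma_I$ has norm $|I|^2/\pi^2$ on $L^2(I)$. So the Gaussian $L^p$ Poincar\'e inequality reads $\|F-\gamma_I(F)\|_{p,\gamma_I}\le C_p|I|\,\|1_I\nabla F\|_{p,\gamma_I}$ (see \cite{Bo} for both Gaussian inequalities). One more use of H\"older's inequality gives $E_I(f_1f_2)\le C|I|^2\Gamma_I$. By (\ref{two}), $\kappa\le\frac{18}{25}\kappa+C$. Hence $\kappa\le C$, and we let $c\downarrow0$.
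\end{proof}

Next we replace the drift by its conditional means on growing intervals, as in the Boltzmann--Gibbs principle of \cite{GJ}. Integration by parts bounds these means without any multiplication of distributions.

\begin{lem}\label{form}
Let $b$ be smooth, $0<\ell\le1$, $F\in\FC$, and $h\in C^1[0,1]$ with $h(0)=h(1)=0$. Then
\[
\Big|\int\la h,b(X)\ra F^2d\mu\Big|\le C(\|h\|+\ell\|h'\|)\Big(\ell^{\alpha/2}\|F\|_\mu^2+\ell^{(\alpha+3)/2}\|F\|_\mu\|\nabla F\|_\mu\Big).
\]
\end{lem}
\begin{proof}
Let $\ell_j=2^{-j}$. For $0<i<2^j$, let $\Delta_{j,i}$ be the tent function of height one on $I_{j,i}=[(i-1)\ell_j,(i+1)\ell_j]$, and put $c_{j,i}=E_{I_{j,i}}\la\Delta_{j,i},b(X)\ra$. With $I=I_{j,i}$, Gaussian integration by parts in the direction $\Delta_{j,i}$ gives
\[
c_{j,i}=\ell_j^{-1}E_I\beta_{i\ell_j}=\ell_j^{-1}\int\beta_{i\ell_j}(\rho_I-1)\,d\gamma_I .
\]
By (\ref{near}),
\begin{equation}\label{c}
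|c_{j,i}|\le C\ell_j^{\sigma/2}=C\ell_j^{1+\alpha/2}.
\end{equation}
Choose $j_0\ge1$ with $\ell/2\le\ell_{j_0}\le\ell$, and write $|h|=\|h\|+\ell\|h'\|$. For $j\ge j_0$ we have $\ell_j\sum_ih(i\ell_j)^2\le C|h|^2$. Put $\Sigma_j=\sum_ih(i\ell_j)c_{j,i}$. Then $|\Sigma_{j_0}|\le C\ell^{\alpha/2}|h|$. Since $b$ is bounded and Lipschitz, $\Sigma_j\to\la h,b(X)\ra$ boundedly on continuous paths.

Define
\[
D_{j,i}=\tfrac12c_{j+1,2i-1}+c_{j+1,2i}+\tfrac12c_{j+1,2i+1}-c_{j,i}.
\]
The same combination of tent functions is zero, so $E_{I_{j,i}}D_{j,i}=0$. We can write
\[
\Sigma_{j+1}-\Sigma_j=\sum_ih(i\ell_j)D_{j,i}+r_j .
\]
Here $r_j$ is the sum, over odd $i$, of $c_{j+1,i}$ times the difference between $h(i\ell_{j+1})$ and the average of $h((i\pm1)\ell_{j+1})$. By (\ref{c}), $|r_j|\le C\ell_j^{1+\alpha/2}\|h'\|$. As $\alpha>-2$, we get $\sum_{j\ge j_0}|r_j|\le C\ell^{\alpha/2}|h|$.

Finally, with $I=I_{j,i}$, Lemma \ref{poin} gives
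\[
\Big|\int D_{j,i}F^2d\mu\Big|=\Big|\int D_{j,i}\big(F^2-(E_IF)^2\big)d\mu\Big|\le C\ell_j^{2+\alpha/2}\|F\|_\mu\|1_I\nabla F\|_\mu .
\]
Multiply by $|h(i\ell_j)|$ and sum over $i$. Almost every point lies in at most two of the intervals, so the sum is at most $C\ell_j^{(\alpha+3)/2}|h|\,\|F\|_\mu\|\nabla F\|_\mu$. Summation over $j\ge j_0$ completes the proof.
\end{proof}

For a solution $u$ with smooth drift, put
\[
K_{s,t}=\int_s^tS_{t-r}\,b(u_r)\,dr .
\]
We shall use the entropy inequality $\int f\,d\nu\le\Ent(\nu|\nu')+\log\int e^fd\nu'$ several times.

\begin{lem}\label{drift}
Let $b$ be smooth and let $u$ have initial law $\nu$ with $\mathcal H=\Ent(\nu|\mu)<\infty$. Then
\[
E_\nu\|K_{0,\tau}\|^2\le C_T\,\tau^{2-\delta}(\tau^{-1/2}+\mathcal H)^\delta,\qquad0<\tau\le T .
\]
\end{lem}
\begin{proof}
For bounded continuous $\Phi_r(w)$, the Feynman--Kac formula and the spectral theorem give (cf. \cite[Appendix 1.7]{KL})
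\begin{equation}\label{FK}
\log E_\mu\exp\int_0^\tau\Phi_r(u_r)dr\le\int_0^\tau\sup_{F\in\FC,\,\|F\|_\mu=1}\Big\{\int\Phi_rF^2d\mu-\cE(F,F)\Big\}dr .
\end{equation}
Let $N=\lceil\tau^{-1/2}\rceil$ and divide the indices $k$ into the blocks $[1,N]$, $(N,2N]$, $(2N,4N]$, and so on. Let $\Pi$ be the projection on the span of one block, and let $n$ be its largest index. For a unit vector $h\in\Pi H$, the functions $h_r=S_{\tau-r}h$ satisfy
\[
\|h_r'\|\le\pi n\|h_r\|,\qquad\int_0^\tau(\|h_r\|+\|h_r\|^2)dr\le C_Tn^{-2}.
\]
Take $\ell=(n^2(n+\mathcal H))^{-1/3}\le1/n$. By (\ref{FK}) and Lemma \ref{form}, for $\lambda>0$,
\[
\log E_\mu e^{\lambda\la h,K_{0,\tau}\ra}\le\lambda A_1+\lambda^2A_2,\qquad
A_1=C_Tn^{-2}\ell^{\alpha/2},\quad A_2=C_Tn^{-2}\ell^{\alpha+3}.
\]
The unit sphere of $\Pi H$ has a $\frac12$-net of at most $5^n$ points. Hence $Y=(\frac12\|\Pi K_{0,\tau}\|-A_1)^+$ satisfies $P_\mu(Y>y)\le5^ne^{-y^2/4A_2}$, and so $E_\mu e^{Y^2/8A_2}\le1+5^n$. The path laws $P_\nu$ and $P_\mu$ have relative entropy $\mathcal H$. The entropy inequality yields
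\[
E_\nu\|\Pi K_{0,\tau}\|^2\le CA_1^2+CA_2(n+\mathcal H)\le C_Tn^{-4+2\delta}(n+\mathcal H)^\delta .
\]
It remains to sum over $n=N,2N,4N,\dots$.
\end{proof}

The preceding lemma bounds the drift term by the entropy. The converse bound comes from the time-shifted Girsanov method of \cite{MS,MRS}. Together they give a closed inequality.

\begin{lem}\label{boot}
Let $b$ be smooth and $\|w\|_\theta\le R$. With constants depending also on $R$ and $T$, the estimates (\ref{ent}) and (\ref{tv}) hold, and for $0\le s<t\le T$,
\begin{equation}\label{tight}
E_w\|K_{0,t}\|_{1+\ep/2}^2\le Ct^{\ep/2},\qquad E_w\|K_{0,t}-K_{0,s}\|^2\le C(t-s)^{1+\ep/2}.
\end{equation}
\end{lem}
\begin{proof}
Let $\nu_t$ be the law of $u_t$. Let $\Lambda$ be the least constant such that
\[
E_w\|K_{s,t}\|^2\le\Lambda(t-s)^{1+\ep},\qquad0\le s<t\le T .
\]
It is finite because $b$ is bounded. Fix $t$ and put $t_j=t(1-2^{-j})$. Define a bounded adapted process $z$ by $z_r=0$ for $r<t_1$ and
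\[
z_r=(t_{j+2}-t_{j+1})^{-1}S_{r-t_{j+1}}K_{t_j,t_{j+1}},\qquad t_{j+1}\le r<t_{j+2},\quad j\ge0 .
\]
Then
\begin{equation}\label{shift}
K_{0,t}=\sum_{j\ge0}S_{t-t_{j+1}}K_{t_j,t_{j+1}}=\int_0^tS_{t-r}z_r\,dr .
\end{equation}
Thus $u_t=S_tw+\int_0^tS_{t-r}(dW_r+z_rdr)$, and Girsanov's theorem gives
\begin{equation}\label{gir}
\Ent(\nu_t|\gamma_t^w)\le\frac12E_w\int_0^t\|z_r\|^2dr\le C\Lambda t^\ep .
\end{equation}
Put $r_k=e^{-k^2\pi^2t}$. A Gaussian computation in each coordinate shows that
\begin{equation}\label{meh}
\log\int\Big(\frac{d\gamma_t^w}{d\gamma}\Big)^2d\gamma
=\sum_k\Big(\frac{r_kk^2\pi^2\la w,e_k\ra^2}{1+r_k}-\frac12\log(1-r_k^2)\Big)\le CR^2t^{\theta-1}+Ct^{-1/2}.
\end{equation}
By the entropy inequality, $\Ent(\nu_t|\gamma)$ is at most $2\Ent(\nu_t|\gamma_t^w)$ plus the quantity (\ref{meh}). In the same way, $\Ent(\nu_t|\mu)\le2\Ent(\nu_t|\gamma)+\log\int\rho^{-1}d\gamma$. Consequently
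\[
\Ent(\nu_t|\mu)\le C(1+\Lambda)t^{\theta-1},\qquad0<t\le T .
\]
Suppose that $\tau=t-s\le s$. The Markov property and Lemma \ref{drift} give
\[
E_w\|K_{s,t}\|^2\le C(1+\Lambda)^\delta\tau^{2-\delta+\delta(\theta-1)}=C(1+\Lambda)^\delta\tau^{1+\ep}.
\]
If $t>2s$, we cut $[s,t]$ at $t/2,t/4,\dots$ and get the same bound from the triangle inequality. Hence $\Lambda\le C(1+\Lambda)^\delta$. Since $\delta<1$, it follows that $\Lambda\le C$.

Now (\ref{gir}) is (\ref{ent}). Also $\Ent(\gamma_s^w|\gamma_s^{w'})\le\|w-w'\|^2/2s$. By Pinsker's inequality, for $0<s\le t$,
\[
\|p_t(w,\cdot)-p_t(w',\cdot)\|_{TV}\le\|p_s(w,\cdot)-p_s(w',\cdot)\|_{TV}\le Cs^{\ep/2}+Cs^{-1/2}\|w-w'\| .
\]
The choice $s=\|w-w'\|$ gives (\ref{tv}). Put $q=1+\ep/2$. The first bound in (\ref{tight}) follows from the series in (\ref{shift}) and $\|S_rf\|_q\le Cr^{-q/2}\|f\|$. The second follows from $K_{0,t}-K_{0,s}=K_{s,t}+(S_{t-s}-1)K_{0,s}$ and $\|(S_r-1)f\|\le Cr^{q/2}\|f\|_q$.
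\end{proof}

\noindent\textbf{Proof of Theorem \ref{main}.} Let $b_n$ be as in (i). An index $n$ marks the objects associated with $b_n$, and $R_\lambda$ denotes the resolvent of $\cE$. Let $\phi$ be bounded and Lipschitz on $H$, and let $\lambda>0$.

(a) We show that $F_n=R_\lambda^n\phi$ converges to $R_\lambda\phi$ weakly in $L^2(\gamma)$. We have $|F_n|\le\|\phi\|_\infty/\lambda$ and
\begin{equation}\label{res}
\int\Big(\lambda F_n\Psi+\frac12\la\nabla F_n,\nabla\Psi\ra-\phi\Psi\Big)\rho_n\,d\gamma=0,\qquad\Psi\in D(\cE^n).
\end{equation}
The choice $\Psi=F_n$ shows that $\rho_n^{1/2}\nabla F_n$ is bounded in $L^2(\gamma;H)$. By (\ref{rho}), $(F_n)$ is bounded in $\D^{3/2}$. Let $F$ be the weak limit of a subsequence. By (\ref{rho}) again, $\rho_n^{1/2}\nabla F_n\to\rho^{1/2}\nabla F$ weakly along this subsequence. So $\|\nabla F\|_\mu<\infty$, and Proposition \ref{paste} gives $F\in D(\cE)$. For $\Psi\in\FC$ we can pass to the limit in (\ref{res}). Hence $F=R_\lambda\phi$, which proves the claim.

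(b) Fix $w\in H^\theta$. We have $u^n_t=S_tw+v_t+K^n_{0,t}$, where $v$ is the stochastic convolution and $E\|v_t\|_\theta^2\le Ct^{1/2-\theta}$. By (\ref{tight}) and Kolmogorov's criterion, $(P_w^{b_n})_n$ is tight. Moreover,
\begin{equation}\label{init}
E_w\|u_t^n-S_tw\|_\theta^2\le C(t^{1/2-\theta}+t^{\ep/2}),\qquad t\le T .
\end{equation}
The Markov property and (\ref{ent}) give, uniformly in $n$,
\[
\Big|F_n(w)-\int F_n\,d\gamma_s^w\Big|\le Cs^{\ep/2},\qquad0<s\le1 .
\]
The integral converges as $n\to\infty$, by (a) and (\ref{meh}). Thus $F_n(w)$ converges. By uniqueness of Laplace transforms, all limit points of $(P_w^{b_n})$ have the same one-dimensional marginals $p_t(w,\cdot)$. The bounds (\ref{ent}), (\ref{tv}) and (\ref{init}) pass to the limit by lower semicontinuity. This proves (iii).

(c) Suppose that $f_n$ are uniformly bounded Borel functions which converge, uniformly on each ball of $H^\theta$, to a function $f$ that is $H$-continuous on these balls. By (b) and (\ref{init}), $p_t^nf_n\to p_tf$ pointwise on $H^\theta$. By (\ref{tv}) and compactness, the convergence is again uniform on balls, with an $H$-continuous limit. By induction, the finite-dimensional distributions converge to those of a Markov process with transition function $(p_t)$. Together with tightness, this shows that $P_w^{b_n}$ converges. Interlacing two sequences shows that the limit depends only on $b$, so (i) holds.

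By (a), the resolvent of $(p_t)$ is a version of $R_\lambda$. Lemma \ref{poin} with $I=[0,1]$ passes to the limit by (\ref{rho}) and gives the spectral gap. This proves (ii). \hfill$\Box$

\section{Remarks on the exponent $-2$}\label{s3}

Although scaling suggests the exponent $-3$, Theorem \ref{main}(i) is false for every $\alpha\le-2$, even when $b=0$.

\begin{prop}\label{sharp}
There are smooth $b_n$, bounded in $\cC^{-2}$ and tending to $0$ in $\cC^\alpha$ for all $\alpha<-2$, such that $P_w^{b_n}$ does not converge to $P_w^0$ for a set of $w$ of positive $\gamma$-measure.
\end{prop}
\begin{proof}
Take a nonzero $\psi\in C_c^\infty(\mathbb R)$, and put $g_n(a)=\psi(a)\sin(na)$ and $b_n=g_n''-g_n$. The $g_n$ are uniformly bounded and their primitives $G_n$ tend to $0$ uniformly. By interpolation, $b_n$ has the stated convergence.

Under $\gamma$, write $dX=dB-X\,dx/(1-x)$. It\^o's formula for $G_n(X)$ gives
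\[
U_n=-4\int_0^1g_n(X)\,dB+4\int_0^1g_n(X)\frac{X}{1-x}\,dx-2\int_0^1G_n(X)\,dx .
\]
Almost surely the occupation measure of $X$ is absolutely continuous. By the Riemann--Lebesgue lemma, $\int_0^1k(x)e^{inX_x}dx\to0$ for all $k\in L^1(0,1)$. Hence
\[
e^{U_n}=Z_n\exp\Big(4\int_0^1\psi^2(X)\,dx+o(1)\Big)\quad\text{a.s.},
\]
where $Z_n$ is the stochastic exponential of $-4\int g_n(X)dB$ at time $1$. Both factors are bounded in every $L^p(\gamma)$.

Let $Z'$ be the stochastic exponential of $\int k\,dB$, with $k$ bounded and deterministic. Then $Z_nZ'$ is a stochastic exponential multiplied by $\exp(-4\int_0^1k\,g_n(X)dx)$, and the latter tends to $1$ boundedly. So $\int Z_nZ'd\gamma\to1$. Such $Z'$ are total in $L^2(\gamma)$, whence $Z_n\to1$ weakly. It follows that $\mu_n$ converges weakly to
\[
\mu_*={\rm const}\cdot\exp\Big(4\int_0^1\psi^2(X)\,dx\Big)\gamma\ne\gamma .
\]

The constants in (\ref{Z}) and Lemma \ref{poin} depend only on $\sup_n\|g_n\|_\infty$. Thus, for bounded continuous $\phi$, there are $C,c>0$ such that
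\[
\Big|\int p_t^n\phi\,d\gamma-\int\phi\,d\mu_n\Big|\le Ce^{-ct}\quad\text{for all }n,t .
\]
Suppose that $P_w^{b_n}\to P_w^0$ for $\gamma$-almost every $w$. Since $\gamma$ is invariant for $b=0$, letting $n\to\infty$ and then $t\to\infty$ gives $\gamma=\mu_*$. This is a contradiction.
\end{proof}

The measure $\mu_*$ is reversible for the drift $2(\psi^2)'$. Thus a theory for $\alpha\le-2$ has to keep track of a term quadratic in the drift. We do not develop such a theory here.

\section{Representation of the drift and uniqueness}\label{s4}

We return to the setting of Theorem \ref{main}. Put $b_\eta=b*\varphi_\eta$ and, for $F\in\FC$,
\[
L_\eta F(w)=\frac12\sum_k\big(\partial_{e_k}^2F(w)+\la w,e_k''\ra\partial_{e_k}F(w)\big)+\la b_\eta(w),\nabla F(w)\ra .
\]
For $\Phi\in L^2(\mu)$, let $\|\Phi\|_*=\sup\{\int\Phi\Psi\,d\mu:\cE_1(\Psi,\Psi)\le1\}$, where $\cE_1=\cE+(\cdot,\cdot)_{L^2(\mu)}$. The following notion is modelled on the energy solutions of \cite{GP,GrP}.

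\begin{defin}\label{def}
Let $W$ be a cylindrical Wiener process on $H$ with respect to a filtration $(\mathcal F_t)$. A continuous adapted $H$-valued process $u$ is an energy solution of (\ref{SHE}) if the following hold for all $0<s<t$.

(i) The law of $u_t$ is absolutely continuous with respect to $\gamma$, and $\|u_r-w\|_\theta\to0$ in probability as $r\downarrow0$.

(ii) If $\Phi_k$ are Borel functions of at most linear growth with $\|\Phi_k\|_{1,\mu}\to0$ or $\|\Phi_k\|_*\to0$, then $\int_s^t\Phi_k(u_r)dr\to0$ in probability.

(iii) For every $F\in\FC$, with the limit taken in probability,
\[
F(u_t)-F(u_s)=\lim_{\eta\downarrow0}\int_s^tL_\eta F(u_r)dr+\int_s^t\la\nabla F(u_r),dW_r\ra .
\]
\end{defin}

Applied to truncations of $\la\cdot,e_k\ra$, condition (iii) gives the weak form of (\ref{SHE}):
\[
\la u_t-u_s,e_k\ra=\frac12\int_s^t\la u_r,e_k''\ra dr+\lim_{\eta\downarrow0}\int_s^t\la b_\eta(u_r),e_k\ra dr+\la W_t-W_s,e_k\ra .
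\]

\begin{thm}\label{energy}
Assume (\ref{par}). For every $b\in\cC^\alpha$ and $w\in H^\theta$, equation (\ref{SHE}) has an energy solution, and every energy solution has law $P_w$.
\end{thm}

The proof is given at the end of the section. It rests on the next lemma, which is where we use that $\varphi$ is even. The same cancellation underlies the symmetric integral of Russo and Vallois; compare the treatment of one-dimensional SDEs in \cite{FRW}.

\begin{lem}\label{comm}
Let $b$ be smooth, $0<\eta\le1$ and $I=[x-\ell,x+\ell]\subset[0,1]$. Then
\[
\|E_I(b_\eta-b)(X_x)\|_\mu\le C\eta^\sigma\ell^{-1}.
\]
\end{lem}
\begin{proof}
Let $y,z$ be the boundary values on $I$, and let $n_t$ be the centred Gaussian density with variance $t$. Let $q_t(y',a)$ be $n_t(a-y')$ times the mean of $e^{U_{[0,t]}}$ over the Brownian bridge from $y'$ to $a$. Under $\mu_I$, the variable $X_x$ has density
\[
\omega(a)=q_\ell(y,a)\,q_\ell(z,a)/q_{2\ell}(y,z).
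\]
Adding a constant to $G$ does not change $\omega$, so we may assume that $G(y)=0$. Put
\[
\xi=\frac{a-(y+z)/2}{\sqrt\ell},\qquad D=\frac{|y-z|}{\sqrt\ell},
\]
and let $Q$ stand for a factor of the form $Ce^{C(|\xi|+D)}$.

Fix $y'\in\{y,z\}$. The Feynman--Kac formula gives $\partial_tq=\frac12q''+2(g'-G)q$. Therefore $v(t,\cdot)=e^{4G}q_t(y',\cdot)$ satisfies
\[
\partial_tv=\tfrac12v''-4gv'+(8g^2-2G)v .
\]
By (\ref{Z}), $v\le Qn_\ell(a-y')$ on the cylinder $[\ell/2,\ell]\times[a-\sqrt\ell,a+\sqrt\ell]$. The function $e^{2G(a)t}v$ solves the same equation with $G-G(a)$ in place of $G$, and these coefficients have $\sigma$-H\"older norms at most $C$ on the cylinder. The interior Schauder estimate \cite[Chapter 3]{Fr} gives
\[
\ell^{j/2}|\partial_a^jv(\ell,a)|\le Qn_\ell(a-y'),\qquad j=0,1,2 .
\]
By (\ref{Z}) again, $q_{2\ell}(y,z)\ge C^{-1}e^{-CD}n_{2\ell}(y-z)$. Hence $\omega=e^{-8G}\omega_0$, where $\ell^{j/2}|\omega_0^{(j)}(a)|\le Q\ell^{-1/2}e^{-\xi^2}$ for $j\le2$. With $\omega_1=e^{-8G}\omega_0'$ we obtain
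\begin{equation}\label{om}
\omega'=-8g\omega+\omega_1,\qquad\int(|\omega'|+|\omega_1'|)\,da\le C\ell^{-1}e^{CD}.
\end{equation}

Let $g_\eta=g*\varphi_\eta$, so that $|g_\eta-g|\le M\eta^\sigma$. Integration by parts gives
\begin{equation}\label{split}
\int(b_\eta-b)\omega=8\int g_\eta'g\omega+4\int g^2\omega'+\int(g_\eta-g)(\omega_1'-\omega).
\end{equation}
Since $\varphi_\eta'$ is odd,
\begin{align*}
\int g_\eta'g\omega&=\frac12\iint\varphi_\eta'(a-a')g(a)g(a')\big(\omega(a)-\omega(a')\big)\,da\,da'\\
&=\frac12\int c\,\varphi_\eta'(c)\int_0^1\!\!\int g(a+(1-r)c)\,g(a-rc)\,\omega'(a)\,da\,dr\,dc .
\end{align*}
We have $\int c\varphi_\eta'(c)dc=-1$ and $\int|c\varphi_\eta'(c)|dc\le C$. So the last expression differs from $-\frac12\int g^2\omega'$ by at most $C\eta^\sigma\int|\omega'|$. By (\ref{om}), the absolute value of (\ref{split}) is at most $C\eta^\sigma\ell^{-1}e^{CD}$. Under $\gamma$, $D$ is the modulus of a centred Gaussian variable with variance at most $2$. Thus $\|e^{CD}\|_\mu\le C$ by (\ref{Z}).
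\end{proof}

\begin{prop}\label{gen}
Let $b\in\cC^\alpha$ and $F\in\FC$. For $0<\eta\le1$ and $\Psi\in D(\cE)$,
\[
\Big|\int L_\eta F\;\Psi\,d\mu+\cE(F,\Psi)\Big|\le C_F\,\eta^\sigma\,\cE_1(\Psi,\Psi)^{1/2}.
\]
\end{prop}
\begin{proof}
We may assume that $\Psi\in\FC$ and, by (\ref{rho}), that $b$ is smooth. Put $f=b_\eta-b$ and $\Psi_k=\Psi\,\partial_{e_k}F$. By integration by parts, the expression to be estimated is the finite sum
\[
\sum_k\int_0^1e_k(x)\int f(X_x)\Psi_k\,d\mu\,dx .
\]
Fix $x$. Put $d=x\wedge(1-x)$, $I_j=[x-2^{-j}d,x+2^{-j}d]$ and $\zeta_j=E_{I_j}f(X_x)$. Then $\zeta_j\to f(X_x)$ boundedly and $E_{I_j}\zeta_{j+1}=\zeta_j$. By Lemmas \ref{poin} and \ref{comm},
\begin{align*}
\Big|\int f(X_x)\Psi_k\,d\mu\Big|&=\Big|\int\zeta_0\Psi_k\,d\mu+\sum_{j\ge0}\int(\zeta_{j+1}-\zeta_j)(\Psi_k-E_{I_j}\Psi_k)\,d\mu\Big|\\
&\le C\eta^\sigma\Big(d^{-1}\|\Psi_k\|_\mu+\sum_{j\ge0}\|1_{I_j}\nabla\Psi_k\|_\mu\Big).
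\end{align*}
Now $|e_k(x)|\le Ckd$ and $\int_0^1\|1_{I_j}\nabla\Psi_k\|_\mu\,dx\le C2^{-j/2}\|\nabla\Psi_k\|_\mu$. Since $\cE_1(\Psi_k,\Psi_k)\le C_F\cE_1(\Psi,\Psi)$, the result follows.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{energy}.} (a) Existence. The closure of a gradient form on $H$ is local and quasi-regular \cite[Sections IV.4 and V.1]{MR}. By Theorem \ref{main}(ii), the associated diffusion started from $\mu$ has law $P_\mu=\int P_w\,\mu(dw)$. For $F\in D(\cE)$, Fukushima's decomposition \cite[Theorem VI.2.5]{MR} reads
\[
\tilde F(u_t)-\tilde F(u_0)=M_t^{[F]}+N_t^{[F]},\qquad\la M^{[F]}\ra_t=\int_0^t\|\nabla F(u_r)\|^2dr,
\]
where $\tilde F$ is a quasi-continuous version (see \cite{AR} for the bracket). By L\'evy's theorem, the martingale parts of the functions $\la\cdot,e_k\ra$ are the coordinates of a cylindrical Wiener process $W$. A computation of brackets gives $M^{[F]}=\int\la\nabla F(u),dW\ra$ for $F\in\FC$.

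By stationarity and symmetry, for $\Phi\in L^2(\mu)$,
\begin{equation}\label{KV}
E_\mu\Big(\int_0^t\Phi(u_r)dr\Big)^2=2\int_0^t(t-r)(\Phi,p_r\Phi)_{L^2(\mu)}dr\le2te^t\|\Phi\|_*^2 .
\end{equation}
This bound and stationarity give Definition \ref{def}(ii) under $P_\mu$. Let $L$ be the generator of $\cE$. Given $F\in\FC$, take $F_k\in D(L)$ with $F_k\to F$ in $D(\cE)$. Then $\int_0^tLF_k(u_r)dr=N_t^{[F_k]}\to N_t^{[F]}$ in $L^2(P_\mu)$. By (\ref{KV}) and Proposition \ref{gen},
\[
E_\mu\Big(N_t^{[F]}-\int_0^tL_\eta F(u_r)dr\Big)^2\le C_F\,te^t\eta^{2\sigma}.
\]
This gives Definition \ref{def}(iii) under $P_\mu$.

Under $P_w$, condition (i) follows from (\ref{ent}), (\ref{meh}) and (\ref{init}). For $s>0$, the law of $(u_{s+r})_{r\ge0}$ is then absolutely continuous with respect to $P_\mu$. We define $W_{s+r}-W_s$ by evaluating the above additive functionals on the shifted path. These Wiener increments are consistent in $s$, so they extend to $s=0$. Conditions (ii) and (iii) carry over by absolute continuity.

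(b) Uniqueness. Let $u$ be an energy solution. Let $\phi$ be bounded and continuous, let $\lambda,s>0$, and put $F=\int_0^\infty e^{-\lambda t}p_t\phi\,dt$ on $H^\theta$ and $F=0$ elsewhere. Then $F\in D(L)$ and $LF=\lambda F-\phi$. Choose $F_k\in\FC$ with $F_k\to F$ in $D(\cE)$. By (ii), applied to $\|\nabla F_k-\nabla F_l\|^2$, the processes $\int_s^\cdot\la\nabla F_k(u),dW\ra$ converge in probability, locally uniformly, to a continuous local martingale $M$.

Fix $t>s$. By Proposition \ref{gen} and (iii), we can choose $\eta_k$ so small that $\|L_{\eta_k}F_k-LF\|_*\to0$ and that the error made by replacing the limit in (iii), for $F_k$, by its value at $\eta_k$ tends to $0$ in probability. Then (i) and (ii) give
\[
M_t=F(u_t)-F(u_s)-\int_s^t(\lambda F-\phi)(u_r)\,dr\quad\text{a.s.}
\]
So $M$ is bounded on bounded time intervals and is a martingale. Since $F$ is bounded, it follows that
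\[
F(u_s)=E\Big[\int_0^\infty e^{-\lambda t}\phi(u_{s+t})\,dt\,\Big|\,\mathcal F_s\Big].
\]
By uniqueness of Laplace transforms, $E[\phi(u_{s+t})|\mathcal F_s]=p_t\phi(u_s)$ for all $s,t>0$.

Let $\phi_1,\dots,\phi_n$ be bounded and continuous and let $0<t_1<\dots<t_n$. We have shown that
\[
E\prod_i\phi_i(u_{s+t_i})=E\,\Theta(u_s),\qquad\Theta(w')=E_{w'}\prod_i\phi_i(u_{t_i}).
\]
The function $\Theta$ is continuous on $H^\theta$ by (\ref{tv}). Letting $s\downarrow0$ and using (i), we conclude that $u$ has law $P_w$. \hfill$\Box$

\section{Examples}\label{s5}

Neither of the following drifts belongs to $\cC^\alpha$ for any $\alpha>-3/2$.

\begin{exa}
Let $\omega$ be a sample path of the Brownian bridge, extended periodically to $\mathbb R$, and let $b=\omega''$. Then (\ref{SHE}) describes a string in the periodic white noise potential $-\omega'$. For almost every $\omega$ we have $b\in\cC^\alpha$ for all $\alpha<-3/2$. Note that $2+3/\alpha\downarrow0$ as $\alpha\uparrow-3/2$. Hence Theorems \ref{main} and \ref{energy} apply for every $\theta\in(0,1/2)$ and every $w\in H^\theta$. This answers, for periodic noise, the question raised in the introduction.
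\end{exa}

\begin{exa}
Let $3/2\le p<2$ and $c\ne0$. Let $b$ be the finite part of $c|a|^{-p}$ or the principal value of $c\,{\rm sgn}(a)|a|^{-p}$. Near the origin $b$ is the second derivative of a $(2-p)$-H\"older function, and away from the origin it is bounded. So $b\in\cC^{-p}$. Theorems \ref{main} and \ref{energy} apply, whatever the sign and size of $c$, to all $w\in H^\theta$ with $2-3/p<\theta<1/2$.
\end{exa}

\begin{thebibliography}{99}
\bibitem{AR} S. Albeverio and M. R\"ockner, Stochastic differential equations in infinite dimensions: solutions via Dirichlet forms, Probab. Theory Related Fields 89 (1991).
\bibitem{ABLM} S. Athreya, O. Butkovsky, K. L\^e and L. Mytnik, Well-posedness of stochastic heat equation with distributional drift and skew stochastic heat equation, Comm. Pure Appl. Math. 77 (2024).
\bibitem{Bo} V. I. Bogachev, Gaussian Measures, Amer. Math. Soc., 1998.
\bibitem{BZ} S. K. Bounebache and L. Zambotti, A skew stochastic heat equation, J. Theoret. Probab. 27 (2014).
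\bibitem{BM} O. Butkovsky and L. Mytnik, Weak uniqueness for singular stochastic equations, arXiv:2405.13780.
\bibitem{EA} H. Elad Altman, Bessel SPDEs with general Dirichlet boundary conditions, Electron. J. Probab. 26 (2021).
\bibitem{EZ} H. Elad Altman and L. Zambotti, Bessel SPDEs and renormalised local times, Probab. Theory Related Fields 176 (2020).
\bibitem{FRW} F. Flandoli, F. Russo and J. Wolf, Some SDEs with distributional drift. Part I: General calculus, Osaka J. Math. 40 (2003).
\bibitem{FPS} H. F\"ollmer, P. Protter and A. N. Shiryaev, Quadratic covariation and an extension of It\^o's formula, Bernoulli 1 (1995).
\bibitem{Fr} A. Friedman, Partial Differential Equations of Parabolic Type, Prentice-Hall, 1964.
\bibitem{GJ} P. Gon\c calves and M. Jara, Nonlinear fluctuations of weakly asymmetric interacting particle systems, Arch. Ration. Mech. Anal. 212 (2014).
\bibitem{GrP} L. Gr\"afner and N. Perkowski, Weak well-posedness of energy solutions to singular SDEs with supercritical distributional drift, preprint, 2024.
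\bibitem{GP} M. Gubinelli and N. Perkowski, The infinitesimal generator of the stochastic Burgers equation, Probab. Theory Related Fields 178 (2020).
\bibitem{GyP} I. Gy\"ongy and \'E. Pardoux, On the regularization effect of space-time white noise on quasi-linear parabolic partial differential equations, Probab. Theory Related Fields 97 (1993).
\bibitem{KL} C. Kipnis and C. Landim, Scaling Limits of Interacting Particle Systems, Springer, 1999.
\bibitem{LLZ} C. Labb\'e, T. Le Guerch and L. Zambotti, From skew to reflected SPDEs, arXiv:2609.13014.
\bibitem{MMS} L. Ma, Z.-M. Ma and W. Sun, Fukushima's decomposition for diffusions associated with semi-Dirichlet forms, Stoch. Dyn. 12 (2012).
\bibitem{MR} Z.-M. Ma and M. R\"ockner, Introduction to the Theory of (Non-Symmetric) Dirichlet Forms, Springer, 1992.
\bibitem{MSW} Z.-M. Ma, W. Sun and L.-F. Wang, Fukushima type decomposition for semi-Dirichlet forms, arXiv:1402.4341.
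\bibitem{Mar} F. Martinelli, Lectures on Glauber dynamics for discrete spin models, Lecture Notes in Math. 1717, Springer, 1999.
\bibitem{MRS} J. C. Mattingly, M. Romito and L. Su, The Gaussian structure of the singular stochastic Burgers equation, Forum Math. Sigma 10 (2022).
\bibitem{MS} J. C. Mattingly and T. M. Suidan, The small scales of the stochastic Navier--Stokes equations under rough forcing, J. Stat. Phys. 118 (2005).
\end{thebibliography}
\end{document}
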